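\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\LIS}{\operatorname{LIS}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
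\newcommand{\one}{\mathbf 1}

\title{The scaling limit of increasing subsequences\\ of random walks in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a random walk in $\R^d$, $d\ge2$, whose steps have mean zero,
identity covariance and a finite moment of some order above two. Let $\LIS_n$
be the length of the longest subsequence of its first $n$ positions that is
weakly increasing in every coordinate. Angel, Balka and Peres asked for the
order of magnitude of $\LIS_n$. In the plane they placed it between $n^{1/3}$
and $n^{1/2+o(1)}$.

We prove that $\LIS_n/n^\gamma$ converges in distribution and with all moments,
where $\gamma\in(0,1/2)$ depends only on $d$. Up to a constant factor the limit
is the same for all step distributions. It is a positive, non-constant function
of the Brownian motion to which the walk converges. With finite variance alone,
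the same limit is obtained after dividing by the mean. The exponent is defined
by supermultiplicativity, and we do not find its numerical value.
\end{abstract}

\noindent{\em 2020 Mathematics Subject Classification}: 60G50, 60G17, 60F17, 60K35.\\
{\em Keywords}: random walk, increasing subsequence, scaling limit, universality.

\section{Introduction}

Order $\R^d$ coordinatewise. A sequence $S\colon\N\to\R^d$ is {\bf increasing}
on $A\subset\N$ if $S(s)\le S(t)$ whenever $s<t$ both belong to $A$. We write
$\LIS_n=\LIS(S|_{[0,n)})$ for the largest size of such a set $A\subset[0,n)$.
This paper is about $\LIS_n$ for random walks in dimension $d\ge2$.

For independent real values with a common continuous law this is Ulam's problem.
Its solution came in two stages: the first order asymptotics, due to Vershik and
Kerov \cite{VK} and Logan and Shepp \cite{LS}, and the limit law, due to Baik,
Deift and Johansson \cite{BDJ}. The problem for random walks was introduced by
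Angel, Balka and Peres \cite{ABP}. For centred steps of finite variance in one
dimension they proved that $\E\LIS_n=n^{1/2+o(1)}$, and for the simple random
walk on $\Z$ that $\E\LIS_n\ge c\sqrt n\log n$. In the plane they obtained
\[
 cn^{1/3}\le \E\LIS_n\le n^{1/2+o(1)},
\]
and they asked for the order of magnitude of $\LIS_n$ for the simple random walk
on $\Z^d$, $d\ge2$ \cite[Question~5.2]{ABP}. Later work has concerned one
dimension. Pemantle and Peres \cite{PP} showed that heavy tails change the
exponent, and there are extensive simulations \cite{MSH,MF}. We know of no
published improvement of the bounds of \cite{ABP} for $d\ge2$.

The closest limit theorem is that of Adhikari, Borga, Budzinski, Da Silva and
S\'enizergues \cite{ABBDS}, for permutations sampled from a Brownian separable
permuton. There the length obeys an exact recursion on a tree, and the exponent
is explicit. For a random walk, the best choice in one time interval depends on
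constraints imposed by all the others, and we use a different method.

We first construct the limit. Let $B$ be a standard Brownian motion in $\R^d$.

\begin{mainthm}\label{T:BM}
For every $d\ge2$ there are $\gamma=\gamma_d\in(0,1/2)$, constants $c,C>0$, and a
measurable function $\Lambda$ of $B|_{[0,1]}$ such that, for all $n\ge1$,
\[
 \E\Big|\,n^{-\gamma}\LIS\big((B(i/n))_{0\le i<n}\big)-\Lambda\Big|
 \le Ce^{-c\sqrt{\log n}}.
\]
The variable $\Lambda$ is almost surely positive, has unbounded support, and
satisfies $\E e^{c\Lambda}<\infty$.
\end{mainthm}

Our main result is that $\Lambda$ is the limit for general walks.

\begin{mainthm}\label{T:RW}
Let $S$ be a random walk in $\R^d$, $d\ge2$, with i.i.d.\ steps of mean zero and
identity covariance matrix.
\begin{enumerate}
\item[(i)] The sequence $\E\LIS_n$ is regularly varying with index $\gamma$, and
\[
 \left(\Big(\frac{S(\lfloor nt\rfloor)}{\sqrt n}\Big)_{0\le t\le1},\
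 \frac{\LIS_n}{\E\LIS_n}\right)\longrightarrow
 \left(B|_{[0,1]},\ \frac{\Lambda}{\E\Lambda}\right)
\]
in distribution. All moments of the second coordinate converge.
\item[(ii)] If the steps have a finite moment of some order $p>2$, then there are
$c_S,c>0$, depending on their law, such that
\[
 \E\LIS_n=\big(c_S+O(e^{-c\sqrt{\log n}})\big)\,n^\gamma .
\]
\end{enumerate}
\end{mainthm}

Multiplying a walk by a positive constant does not change $\LIS_n$, so we obtain
the following.

\begin{corollary}
For the simple random walk on $\Z^d$, $d\ge2$, the ratio $\LIS_n/n^{\gamma}$
converges in distribution and with all moments to a positive multiple of
$\Lambda$. In particular, whenever $\omega_n\to\infty$, we have
$n^\gamma/\omega_n\le\LIS_n\le\omega_n n^\gamma$ with probability $1-o(1)$.
\end{corollary}

This answers the question of \cite{ABP}, except that we have no formula for
$\gamma$. The lower bound of \cite{ABP} shows that $\gamma_2\ge1/3$. The
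restriction $d\ge2$ is necessary, because the one-dimensional bounds quoted
above rule out a pure power law for the simple random walk on $\Z$.

The proof has two parts. The first concerns the obstacle that is responsible for
the logarithm in one dimension: an increasing subsequence may stay in a thin
slab, where it is sensitive to the fine structure of the steps. We show that for
$d\ge2$ such subsequences have a strictly smaller exponent. Inside a slab they
are increasing subsequences of a Cauchy process, and these can be lengthened at
every scale by using Brownian excursions. In the second part we attach two
microscopic models to one Brownian motion and compare them. Optimal subsequences
must pass through many copies of a certain local pattern. Exchanging one model
for the other inside these copies brings the upper and lower comparison
constants closer together, at a geometric rate.

Several ideas come from earlier work. Counting the time blocks met at each
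scale, the restart argument of Lemma~\ref{L:tail}, and adding up gains over many
scales all appear in \cite{ABP}. Proving uniqueness by improving bi-Lipschitz
constants is the strategy of Gwynne and Miller \cite{GM} for the Liouville
quantum gravity metric. It was developed further in \cite{DG,DFH}, and used
iteratively by Devlin \cite{De}. Forcing an optimizer through a pattern by
resampling goes back to van den Berg and Kesten \cite{BK}.
Lemma~\ref{L:select} is a greedy lattice animal bound \cite{CGGK} on a tree, and
Lemma~\ref{L:alpha} is related to the straightness argument of Chayes, Pemantle
and Peres \cite{CPP}.

Section~\ref{s:chains} states a general comparison theorem and collects the
tools. The two parts of its proof are in Sections~\ref{s:exp}
and~\ref{s:comp}. Theorems~\ref{T:BM} and~\ref{T:RW} are deduced in
Section~\ref{s:walks}, and Section~\ref{s:open} lists some open questions.

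\section{Chains and decorations}\label{s:chains}

We write $|\cdot|$ for the maximum norm. The oscillation of a function on a set
is the diameter of its image in this norm. For $x\in\R^d$ and $r\in\R$, the point
$x+r$ is obtained by adding $r$ to each coordinate. For sets, $Q\le Q'$ means that
$x\le x'$ for all $x\in Q$ and $x'\in Q'$. A {\bf box} is a product of closed
intervals, possibly unbounded or degenerate, and cubes are boxes. A {\bf slab} of
width $\rho$ is a box that restricts one coordinate to an interval of length
$\rho$ and leaves the others free. All $\sigma$-fields are completed, and
optimizers are chosen by a fixed measurable rule.

Let $\|X\|=\inf\{\rho>0:\E e^{|X|/\rho}\le2\}$. This is a norm. We often use that
\[
 \E\max_{i\le n}X_i^2\le C\log^2(2n)\max_{i\le n}\|X_i\|^2,\qquad
 \E[|X|;\cA]\le C_\eps\|X\|\,\P(\cA)^{1-\eps}.
\]
Positive constants $c,C$ may change from line to line. They depend only on $d$
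and on parameters fixed earlier. Likewise $\epsilon(N)$ stands for
$e^{-c\sqrt{\log N}}$, with a constant $c$ that may change.

\begin{defn}
A {\bf decoration} of $B$ assigns to each interval $[u,u+1)$, $u\in\N$, a finite
set of points $(t,x)$ with positive weights, with distinct times $t\in[u,u+1)$,
and with $|x-B(t)|<1$. The {\bf configuration} in a time interval consists of the
path and the points of all decorations under consideration, translated so that
the path starts at the origin at time $0$. We require the configurations in the
intervals $[u,u+1)$ to be i.i.d.

A {\bf chain} is a set of points of one decoration whose positions increase with
time. We identify a chain $A$ with its set of times, and write $w(A)$ for its
total weight. Let $L(I,R)$ be the largest weight of a chain with times in $I$ and
positions in the box $R$, and let $L(I)=L(I,\R^d)$. We also use $L$ as the name of
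the decoration. It is {\bf $D$-regular} if $\E L([0,1))\ge1/D$ and
$\|L([0,1))\|\le D$.
\end{defn}

Both main theorems will follow from the next one.

\begin{theorem}\label{T:comp}
There is $\gamma=\gamma_d\in(0,1/2)$ with the following property. If $L$ and $L'$
are $D$-regular decorations of the same Brownian motion, then there is
$\kappa\in[c,C]$ such that for all integers $N\ge1$
\[
 cN^\gamma\le\E L([0,N))\le CN^\gamma,\qquad
 \E\big|L([0,N))-\kappa L'([0,N))\big|\le C\epsilon(N)N^\gamma .
\]
The constants depend only on $d$ and $D$.
\end{theorem}

\subsection{Counting blocks}

Let $\tau_x=\inf\{t:B^1(t)>x\}$ and $Y(x)=(B^2,\dots,B^d)(\tau_x)$. Then $Y$ is an
isotropic Cauchy process in $\R^{d-1}$. We treat $B$ and $Y$ together, writing
$(Z,b)$ for either $(B,4)$ or $(Y,2)$. In both cases $Z(b\,\cdot)$ has the law of
$2Z$.

\begin{defn}
A {\bf block of level $j$} is an interval $[ub^j,(u+1)b^j)$ with $u\in\N$. For a
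finite set $A\subset[0,b^k)$ let $N_j(A)$ be the number of blocks of level $j$
that meet $A$, and let $T_j(A)=\sum_{i=j}^kN_i(A)$. We call $A$ a {\bf loose chain}
if every coordinate of $Z(t)-Z(s)$ exceeds $-2$ for all $s<t$ in $A$. Let $W_k$ be
the maximum of $N_0(A)$ over loose chains $A\subset[0,b^k)$. Let $U_k$ be the same
maximum over those $A$ on which some coordinate of $Z$ has oscillation less than
$12$.
\end{defn}

Every chain of a decoration is a loose chain for $B$. By scaling, the maximum of
$N_j(A)$ over loose chains in $[0,b^k)$ is bounded by a copy of $W_{k-j}$. For
lower bounds we need stricter objects, which are defined for $B$ only.

\begin{defn}
A {\bf staircase} of size $n$ consists of disjoint time intervals
$J_1\le\dots\le J_n$ of length $2$ and unit cubes $Q_1\le\dots\le Q_n$ with
$B(J_i)\subset Q_i$. Let $V_k$ be the largest size of a staircase in $[0,4^k)$, and
let $v_k=\E V_k$.

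A {\bf $K$-rung of level $j$} is a pair $(I,Q)$, where $I$ is a block of level $j$
and $Q$ is a cube of side $2^j$ whose centre is within $K2^j$ of the values of $B$
at both ends of $I$. A {\bf $K$-ladder} is a sequence of such rungs with distinct
increasing blocks and with $Q_1\le Q_2\le\cdots$. Whether a sequence is a ladder
depends only on the {\bf skeleton} $\cS_j=(B(u4^j))_{u\in\N}$. Let $M_k(K)$ be the
largest size of a $K$-ladder of level $0$ in $[0,4^k)$.
\end{defn}

Clearly $V_k\le W_k$ and $V_k\le M_k(1)$. Given $\cS_j$, the configurations in the
blocks of level $j$ are independent.

\begin{lemma}\label{L:tail}
Let $X$ be $W_k$, $U_k$, $V_k$ with $k\ge1$, or $\LIS_n$ for any random walk. Then
$\|X\|\le C\,\E X$ and $\P(X\ge\E X/2)\ge c$.
\end{lemma}

\begin{proof}
Run the process until the count first reaches $\ell$, and restart the count. For
$W_k$ and $U_k$ we stop at an integer time. The strong Markov property gives
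$\P(X\ge i\ell)\le\P(X\ge\ell)^i$. Take $\ell=\lceil2\E X\rceil$ and note that
$\E X\ge\min(1,v_1)>0$. The second claim follows from the Paley--Zygmund
inequality.
\end{proof}

\begin{lemma}\label{L:select}
Let $\xi_I\ge0$ be independent, indexed by the blocks $I\subset[0,b^k)$ of level
$j$, with $\|\xi_I\|\le\rho$. There is $\cE\ge0$ with $\|\cE\|\le1$ such that for all
finite $A\subset[0,b^k)$
\[
 \sum_{I\cap A\ne\emptyset}\xi_I\le\rho\,\big(5T_j(A)+\cE\big).
\]
\end{lemma}

\begin{proof}
The blocks of levels $j,\dots,k$ that meet $A$ form a rooted subtree of the
$b$-ary tree, with $T_j(A)$ vertices. There are at most $16^t$ such subtrees with
$t$ vertices. Hence the smallest admissible $\cE$ satisfies
$\E e^{\cE}\le1+\sum_{t\ge1}16^t2^te^{-5t}\le2$.
\end{proof}

\subsection{Two constructions}

\begin{lemma}\label{L:stack}
Let $X(I)$ be either $L(I)$ or the largest size of a staircase in $I$. For every
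$c_0>0$ there are $r\in\N$ and $p_0,p_1,\ldots>0$, depending only on $c_0$ and $d$,
with the following property. Suppose that a block of level $i$ has $X\ge x$ with
probability at least $c_0$. Then for every $q\ge0$, a block $I$ of level $j=i+q+r$
satisfies $X(I)\ge2^qx$ and $\osc_IB\le2^j/100$ with probability at least $p_q$.
\end{lemma}

\begin{proof}
For $r$ large, a block of level $i$ has $X\ge x$ and oscillation at most
$2^{i+r}/1000$ with probability at least $c_0/2$. Require this of $2^q$
non-adjacent blocks of level $i$ in the interior of $I$. During the remaining time
steer $B$ so that the $u$th of these blocks starts within $2^{i+r}/1000$ of
$B(\inf I)+u2^{i+r}/200$, and so that $\osc_IB\le2^j/100$. By scaling and the
Markov property, the probability of all this is bounded below uniformly in $i$.
The ranges of the chosen blocks increase, with gaps at least $2$ when $r$ is
large. So their chains or staircases can be concatenated.
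\end{proof}

\begin{lemma}\label{L:plant}
Let $I$ be a block of level $j\ge4$. Let $J\subset I$ be an interval with integer
endpoints and length at most $4^{j-1}$, starting at $\inf I+4^{j-1}$. Let $\cA$ be
an event of the configuration in $J$ that implies $\osc_JB\le2^j/4$. Condition on
$\cS_j$, and suppose that $(I,Q)$ is a $K$-rung. Then with probability at least
$c_K\P(\cA)$, the event $\cA$ occurs and $B(J)$ lies in $Q$, at distance at least
$2$ from its boundary.
\end{lemma}

\begin{proof}
Consider the conditional joint law of $B(\inf J)$ and the configuration in $J$. It
has a density with respect to the product of Lebesgue measure and the
unconditioned law. This density is a product of two Gaussian kernels divided by a
third, all with times in $[4^{j-1},4^j]$. It is at least $c_K2^{-dj}$ when $\cA$
occurs and $B(\inf J)$ is within $2^j/8$ of the centre of $Q$.
\end{proof}

\subsection{Links}

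We next show that a loose chain has many well separated pairs of points, provided
that slabs carry little.

\begin{defn}
Fix $H$, and suppose that some blocks have been declared {\bf bad}. A {\bf link of
level $j$} of a loose chain $A$ is a pair $s<t$ in $A$ such that
\[
 4b^j\le t-s\le Hb^j,\qquad Z(t)\ge Z(s)+8\cdot2^j,
\]
and $[s,t]$ meets no bad block of level $j$. Its {\bf anchor} is the first block of
level $j$ that starts at or after $s+2b^j$. Its {\bf cube} is
$\{x:Z(s)+3\cdot2^j\le x\le Z(s)+4\cdot2^j\}$. Links are called disjoint if the
open intervals $(s,t)$ are disjoint. Let $G_j(A)$ be the largest number of disjoint
links of level $j$.
\end{defn}

The anchor lies in $(s,t)$, and the cube lies between $Z(s)+3$ and $Z(t)-4$. Hence
disjoint links of a loose chain have increasing cubes, even when their levels
differ.

\begin{prop}\label{P:link}
Suppose that $\E U_k\le C2^{\sigma k}$ for all $k$, and let $\beta>\sigma\ge0$.
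There are $H$ and $p>0$ such that the following holds. Assume that at each level
the blocks are bad independently, each with probability at most $p$. Then for
$0\le l\le k$ there is $\cE\ge0$ with $\|\cE\|\le C$ such that every loose chain
$A\subset[0,b^k)$ satisfies
\[
 2^{\beta l}T_l(A)\le\sum_{j=l}^k2^{\beta j}N_j(A)
 \le C\sum_{j=l}^k2^{\beta j}G_j(A)+2^{\beta k}\cE .
\]
\end{prop}

\begin{proof}
The first inequality is trivial. For the second, let $H=b^{h_0}$ and fix $j$. Put
$t_0=\min A$. Let $t_{u+1}$ be the first $t\in A$ with $t\ge t_u+4b^j$ and
$Z(t)\ge Z(t_u)+8\cdot2^j$. When there is none, put $t_{u+1}=b^k$ and stop. Call the
sets $A_u=A\cap[t_u,t_{u+1})$ runs, and $t_{u+1}-t_u$ their durations. The last
element of a run fails one of the two conditions. Therefore either
$N_j(A_u)\le5$, or some coordinate of $Z$ has oscillation less than $12\cdot2^j$ on
$A_u$.

Consider first the runs with duration in $(b^{j+h-1},b^{j+h}]$, where $h>h_0$. For a
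block $I$ of level $j+h$, let $U(I)\ge1$ be the copy of $U_h$ obtained by rescaling
$I$. Such a run has $N_j(A_u)\le5\sum_{I\cap A_u\ne\emptyset}U(I)$, and each $I$
meets at most $6$ such runs. By Lemmas~\ref{L:tail} and~\ref{L:select}, together
they contribute at most $C2^{\sigma h}(T_{j+h}(A)+\cE_{j,h})$ to $N_j(A)$, where
$\|\cE_{j,h}\|\le1$.

Every other run contributes at most $H+1$. Unless it is the last run, either
$(t_u,t_{u+1})$ is a link, or $[t_u,t_{u+1}]$ meets a bad block. A bad block meets
at most two of these intervals. Form a set $F$ by taking from each bad block that
occurs one point lying in such an interval. Every point of $F$ is at most $Hb^j$ to
the right of a point of $A$, so $T_j(F)\le(H+1)T_j(A)$. The indicator that a block
is bad has norm at most $1/\log(1/p)$. Lemma~\ref{L:select} now bounds $|F|$, and
altogether
\[
 N_j\le(H+1)(G_j+1)+\frac{CH^2}{\log(1/p)}(T_j+\cE_j)
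 +C\sum_{h_0<h\le k-j}2^{\sigma h}(T_{j+h}+\cE_{j,h}),
\]
with $\|\cE_j\|\le1$ and $C$ independent of $h_0$ and $p$.

Multiply by $2^{\beta j}$ and sum over $l\le j\le k$. Write
$\Phi=\sum_{j=l}^k2^{\beta j}N_j$. Since $\sum_{j=l}^k2^{\beta j}T_j\le C\Phi$, the
terms involving $T$ add up to at most
\[
 C\Big(\frac{H^2}{\log(1/p)}+2^{-(\beta-\sigma)h_0}\Big)\Phi .
\]
This is at most $\Phi/2$ if we choose first $h_0$ large and then $p$ small. The terms
that do not depend on $A$ have total norm at most $C2^{\beta k}$.
\end{proof}

Suppose that $Z=B$ and that every block of level $j$ with oscillation above $K2^j$
is bad. Then the anchor and the cube of a link form a $K'$-rung, where $K'=5K+4$.
So disjoint links of one level give a $K'$-ladder.

\section{The exponent}\label{s:exp}

This section is devoted to the following statement about Brownian motion.

\begin{theorem}\label{T:exp}
There are $0<\sigma<\alpha<1$ such that, for $Z=B$ and all $k\ge1$,
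\begin{equation}\label{e:exp}
 c2^{\alpha k}\le v_k\le\E W_k\le C2^{\alpha k},\qquad \E U_k\le C2^{\sigma k}.
\end{equation}
\end{theorem}

The exponent of Theorem~\ref{T:comp} will be $\gamma=\alpha/2$. Besides standard
facts on local times and excursions \cite[Chapters VI and XII]{RY}, we use one
result from the literature.

\begin{theorem}[Pemantle \cite{P}]\label{t:Pem}
Almost surely, the range of planar Brownian motion on a bounded time interval
contains no line segment of positive length.
\end{theorem}

\subsection{Staircases and slabs}

\begin{lemma}\label{L:super}
For $k\ge0$ and $j\ge1$ we have $v_j\,\E M_k(K)\le C_Kv_{k+j}$. The limit
$\alpha=\lim k^{-1}\log_2v_k$ exists, $0<\alpha\le1$, and $v_k\le C2^{\alpha k}$.
\end{lemma}

\begin{proof}
Cutting time into four gives $v_k\le v_{k+1}\le4v_k+3\le Cv_k$ for $k\ge1$. So it
suffices to prove the first claim for large $j$. By Lemmas~\ref{L:tail}
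and~\ref{L:stack} with $q=0$, a block of level $j-1$ has probability at least $c$ of
having oscillation at most $2^j/4$ and containing a staircase of size at least
$cv_j$. Condition on $\cS_j$ and take a largest $K$-ladder of level $j$ in
$[0,4^{k+j})$. By Lemma~\ref{L:plant}, each rung has probability at least $c_K$ of
carrying such a staircase inside its cube. Concatenating these proves the first
claim.

In particular $v_jv_k\le Cv_{j+k}$. Fekete's lemma gives the limit and the bound
$v_k\le C2^{\alpha k}$. Since $v_k\to\infty$, it also gives $\alpha>0$. Finally
$V_k\le2+\osc_{[0,4^k]}B$, so $\alpha\le1$.
\end{proof}

\begin{lemma}\label{L:sub}
For either process, let $x_k=\E W_k$ and $a=\limsup k^{-1}\log_2x_k$. If $a>0$, then
$x_k\ge c2^{ak}$ for all $k$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:select} to the copies of $W_l$ in the blocks of level $l$. This
gives $x_{k+l}\le Cx_l\sum_{i\le k}x_i$. Suppose that $x_l\le\eps2^{al}$ for some
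$l\ge1$. Choose $a'\in[a/2,a)$ with $(a-a')l\le1$. If $x_i\le C'2^{a'i}$ for all
$i<k+l$, then
\[
 x_{k+l}\le\frac{2C\eps}{1-2^{-a/2}}\,C'2^{a'(k+l)}.
\]
For small $\eps$, induction gives $x_k=O(2^{a'k})$, contrary to the definition of $a$.
\end{proof}

Let $y_k=\E W_k$ for $Z=Y$, and let $\theta=\limsup k^{-1}\log_2y_k$.

\begin{lemma}\label{L:theta}
We have $\theta<1$.
\end{lemma}

\begin{proof}
Otherwise $y_k\ge c2^k$, while $W_k\le2^k$. Take four consecutive blocks of level
$k$ and a large constant $K$. With probability bounded below, the first and the
third both have oscillation at most $K2^k$ and count at least $c2^{k-1}$, and the
first coordinate of $Y$ drops by more than $(2K+2)2^k$ over the second. Then no
loose chain meets both the first and the third. Hence $y_{k+2}\le4y_k-c'2^k$ for all
$k$, with $c'>0$. This makes $y_k/2^k$ negative for large $k$, which is absurd.
\end{proof}

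\begin{lemma}\label{L:slab}
For $Z=Y$ we have $\E U_k\le C(k+1)^2$. For $Z=B$ we have $\E U_k\le C(k+1)^4y_k$.
\end{lemma}

\begin{proof}
We may assume that $k$ is large. Fix a coordinate of $Y$ and an interval of length
$24$. After a visit to the interval, the coordinate stays nearby for a unit of time
with probability at least $c$. Its density at time $t$ is at most $C/t$. So from any
starting point, the number of unit blocks in $[0,2^k)$ containing a visit has mean
at most $Ck$. By the Markov property it has norm at most $Ck$. Outside an event of
probability $C2^{-k}$ we have $|Y|\le4^k$ on $[0,2^k]$, and then only $C4^k$ of the
intervals $[12u,12u+24]$ matter. As $U_k\le2^k$, the first claim follows.

For the second claim it is enough to consider slabs in the first coordinate. For
$x\in k^{-1}\Z$ with $|x|\le2k2^k$, let $Y_x$ be $(B^2,\dots,B^d)$ observed at the
inverse local time of $B^1$ at $x$. By L\'evy's theorem, $Y_x$ is a translate of a
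copy of $Y$. Outside an event of probability at most $C4^{-k}$, the following hold
up to time $4^k+2$, for all these $x$:
\begin{itemize}\itemsep0pt
\item $|B^1|\le k2^k$, and the local time at $x$ is less than $k2^k$;
\item on each unit block, $\osc B\le k$ and $\osc B^1>1/k$;
\item the visits to $x$ made during any one unit of local time meet at most $Ck$
unit blocks.
\end{itemize}
The last property follows from a union bound, because after any visit the local
time has probability at least $c$ of gaining $1$ within a unit of time. Since
$U_k\le4^k$, we may ignore the exceptional event.

Let $A$ be a loose chain on which $B^1$ has oscillation less than $12$. Move each
time in $A$ forward to the next time at which $B^1\in k^{-1}\Z$. This preserves the
order, moves times by at most $2$, and changes $B$ by at most $2k$ and $B^1$ by at
most $1/k$. So for some $x$ we obtain a set of visits to $x$ that meets at least
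$N_0(A)/(Ck)$ unit blocks. The range of the inverse local time is dense in the set
of visits. Passing to local times therefore gives a set $A'\subset[0,k2^k)$ with
$N_0(A')\ge N_0(A)/(Ck^2)$, along which no coordinate of $Y_x$ drops by more than
$Ck$. Choose $r$ so that $2^r$ is comparable to, and larger than, $Ck$. Then
$N_0(A')\le2^rN_r(A')$, and $N_r(A')$ is at most a copy of $W_k$ for a rescaling of
$Y_x$. By Lemma~\ref{L:tail}, the maximum of these copies over $x$ has mean at most
$Cky_k$.
\end{proof}

\begin{lemma}\label{L:ifgap}
If $\theta<\alpha$, then \eqref{e:exp} holds for any $\sigma\in(\theta,\alpha)$.
\end{lemma}

\begin{proof}
The bound on $U_k$ is Lemma~\ref{L:slab}. Apply Proposition~\ref{P:link} to $B$ with
$\sigma<\beta<\alpha$. Declare a block of level $j$ bad if its oscillation exceeds
$K2^j$, where $K$ is large. Links give ladders, so Lemma~\ref{L:super} yields
\[
 \E W_k\le C\sum_{j=0}^k2^{\beta j}\,\E M_{k-j}(K')+C2^{\beta k}
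 \le Cv_{k+1}\sum_{j\ge0}\frac{2^{\beta j}}{v_{j+1}}+C2^{\beta k}\le Cv_k .
\]
Thus $\E W_k$ is comparable to $v_k$. The upper bound now comes from
Lemma~\ref{L:super} and the lower bound from Lemma~\ref{L:sub}.
\end{proof}

\subsection{Two strict inequalities}

\begin{lemma}\label{L:alpha}
We have $\alpha<1$.
\end{lemma}

\begin{proof}
Suppose that $\alpha=1$. By Lemmas~\ref{L:theta} and~\ref{L:ifgap}, both $v_k$ and
$\E W_k$ are of order $2^k$. Take a largest staircase in $[0,4^k)$. Let
$t_1<\dots<t_n$ be the left ends of its intervals and $x_1,\dots,x_n$ the lowest
corners of its cubes. Then $x_{u+1}\ge x_u+1$ and $|B(t_u)-x_u|\le1$, and
$A=\{t_u\}$ is a loose chain. Put $P_u=(u,x_u)\in\R^{1+d}$. Let $\ell_j$ be the
Euclidean length of the polygon through $P_1,P_{1+2^j},P_{1+2\cdot2^j},\dots,P_n$.
It decreases in $j$, and $\E\ell_0\le C2^k$ because the $x_u$ increase.

We choose, in this order, $r$ large, $\delta$ small, $h$ with $2^{-h}\le\delta$, $m$
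large, and $k$ large. For some $j\in\{h,2h,\dots,mh\}$ we have
$\E(\ell_{j-h}-\ell_j)\le C2^k/m$. Cut the sequence $(P_u)$ into pieces of $2^j$
consecutive steps. The expected number of complete pieces is at least $c2^{k-j}$.
Discard pieces of three kinds.
\begin{enumerate}\itemsep0pt
\item The chord is longer than $2^{j+r}$. The expected number of these is at most
$C2^{k-j-r}$.
\item The duration exceeds $4^{j+r}$. These start in distinct blocks of level $j+r$,
so their expected number is at most $\E N_{j+r}(A)\le C2^{k-j-r}$.
\item The polygon through every $2^{j-h}$th point of the piece is longer than the
chord by more than $\delta^22^j$. Their expected number is at most
$C2^{k-j}/(m\delta^2)$.
\end{enumerate}
The expected number of remaining pieces is still at least $c2^{k-j}$, with $c$
independent of $\delta$.

In a remaining piece, the vertices of the polygon in 3 lie within $C_r\delta2^j$ of
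the chord. Their first coordinates are equally spaced, and the slope of the chord is
at most $2^r$. So every point of the chord is within $C_r\delta2^j$ of a vertex. Let
$I$ be the block of level $j+r$ in which the piece starts. It follows that the path
of $(B^1,B^2)$ during $I$ and the next block comes within $C_r\delta2^j$ of every
point of some segment of length at least $2^j$. Call a block with this property
straight. By scaling, compactness and Theorem~\ref{t:Pem}, the probability of being
straight tends to $0$ as $\delta\to0$, uniformly in $j$.

The number of remaining pieces that start in $I$ is at most
\[
 \xi_I=(3+2^{-j}\osc_IB)\,\one\{I\text{ is straight}\},
\]
and $\|\xi_I\|\to0$ as $\delta\to0$. Apply Lemma~\ref{L:select} separately to the
even and the odd blocks. The expected number of remaining pieces is at most
$C\|\xi_I\|(\E T_{j+r}(A)+1)\le C\|\xi_I\|2^{k-j}$. For small $\delta$ this is a
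contradiction.
\end{proof}

\begin{lemma}\label{L:gap}
We have $\theta<\alpha$.
\end{lemma}

\begin{proof}
Suppose that $\theta\ge\alpha$. We build staircases for $B$ from links of $Y$. Fix
$\beta\in(0,\alpha)$. Declare a block of level $j$ for $Y$ bad if $Y$ has oscillation
above $K2^j$ on it, or has no jump of size at least $2^j/K$ in it. For large $K$,
Lemma~\ref{L:slab} allows us to apply Proposition~\ref{P:link}.

\medskip\noindent{\em Step 1: from links to staircases.}
A jump of $Y$ at $x$ corresponds to an excursion of $B$ in the half-space
$\{z_1<x\}$, from $(x,Y(x-))$ to $(x,Y(x))$. Given $Y$, these excursions are
independent. For a jump $y$, the duration $\zeta$ has density proportional to
$\zeta^{-1-d/2}e^{-|y|_2^2/(2\zeta)}$. Given $\zeta$, the depth is a Brownian
excursion and the other coordinates are independent Brownian bridges.

To a link $(s,t)$ of level $j$ attach the excursion of the first jump of size at
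least $2^j/K$ in its anchor. Attach also the cube $Q\subset\R^d$ that is the product
of $[s,s+2^j]$ and the cube of the link. Disjoint links have excursions in the right
time order and increasing cubes $Q$. The cube $Q$ lies at depth at least $2^j$ in the
half-space and within $C2^j$ of the ends of the excursion, and the jump has size in
$[2^j/K,K2^j]$. So after scaling, the geometry ranges over a compact family. With
probability at least $c$, the duration is in $[3\cdot4^j,4\cdot4^j]$ and after time
$4^j$ the excursion is within $2^j/4$ of the centre of $Q$. During the next $4^j$
units of time, on paths that stay in $Q$, its law then has density at least $c$ with
respect to Wiener measure. Lemmas~\ref{L:tail} and~\ref{L:stack} give the following.
\begin{quote}
$(*)$ There are $j_0,c$ and $p_0,p_1,\ldots>0$ such that, for $q\ge0$ and
$j\ge j_0+q$, the excursion attached to a link of level $j$ has conditional
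probability at least $p_q$, given $Y$, of containing a staircase inside $Q$ of size
at least $c2^qv_{j-q}$.
\end{quote}

Let $V^*$ be the largest size of a staircase in $[0,\tau_{2^k}]$. We have
$\P(\tau_{2^k}>4^{k+i})\le C2^{-i}$ and $\|V_{k+i}\|\le C2^{\alpha(k+i)}$, and
$\alpha<1$ by Lemma~\ref{L:alpha}. Splitting according to the size of $\tau_{2^k}$
gives, for every $i\ge0$,
\begin{equation}\label{e:Vstar}
 \E V^*\le v_{k+i}+C2^{\alpha k-ci}.\qquad\text{In particular }\E V^*\le C2^{\alpha k}.
\end{equation}

\medskip\noindent{\em Step 2: there are many links at many levels.}
By $(*)$ with $q=0$ and \eqref{e:Vstar}, the maximum of $G_{j_0}(A)$ over loose chains
$A\subset[0,2^k)$ has mean at most $C2^{\alpha k}$. By scaling,
\begin{equation}\label{e:Gup}
 \E\max_AG_j(A)\le C2^{\alpha(k-j)}\qquad(j_0\le j\le k).
\end{equation}
Proposition~\ref{P:link} with $l=j_0$ gives $y_k\le C2^{\alpha k}$. Hence
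$\theta=\alpha$, and $y_k\ge c2^{\alpha k}$ by Lemma~\ref{L:sub}.

Now let $A$ attain $W_k$, chosen as a function of $Y$. For $j_0\le l\le k$,
Lemma~\ref{L:select} and Proposition~\ref{P:link} give
\[
 c2^{\alpha k}\le C2^{\alpha l}\big(\E T_l(A)+1\big)
 \le C2^{(\alpha-\beta)l}\Big(\sum_{j=l}^k2^{\beta j}\,\E G_j(A)+2^{\beta k}\Big).
\]
If $l+j_1\le k$, then by \eqref{e:Gup} the terms with $j>l+j_1$ and the last term
contribute at most $C2^{\alpha k-(\alpha-\beta)j_1}$. Fix $j_1$ large. We conclude that
every interval $[l,l+j_1]\subset[j_0,k]$ contains a level $j$ with
\begin{equation}\label{e:rich}
 \E G_j(A)\ge c2^{\alpha(k-j)} .
\end{equation}
Taking $l=j_0$ and using $(*)$ shows that $\E V^*\ge c2^{\alpha k}$ for large $k$. By
\eqref{e:Vstar} with a large fixed $i$, it follows that $v_k\ge c2^{\alpha k}$ for all
$k\ge1$.

\medskip\noindent{\em Step 3: adding up the levels.}
Fix $q$, and put $p=\min(p_q,1/8)$ and $m=\lfloor1/(4p)\rfloor$. For large $k$, choose
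$m$ levels $j\ge j_0+q$ that satisfy \eqref{e:rich}, any two of which satisfy
$2^{|j-j'|}>\max(H,K^2)$. At each of them choose $G_j(A)$ disjoint links, as a function
of $Y$. The attached excursions are all distinct: at one level the anchors are
disjoint, and at different levels the jump sizes differ.

Using extra randomness, declare each link successful with conditional probability
exactly $p$, in such a way that success implies the event in $(*)$. Given $Y$, the
successes are independent. A link overlaps at most two chosen links of each higher
level. So with probability at least $p(1-2mp)\ge p/2$, it is successful and overlaps no
successful link of higher level. The links with this property are disjoint, and their
staircases can be concatenated. Each of the $m$ levels contributes in expectation at
least $(p/2)\,c2^{\alpha(k-j)}\,2^q2^{\alpha(j-q)}$. Since $mp\ge1/8$,
\[
 \E V^*\ge c\,2^{(1-\alpha)q}\,2^{\alpha k},
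\]
where $c$ does not depend on $q$. For large $q$ this contradicts \eqref{e:Vstar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:exp}]
Combine Lemmas~\ref{L:ifgap}, \ref{L:alpha} and~\ref{L:gap}.
\end{proof}

\section{Comparison of decorations}\label{s:comp}

Here we prove Theorem~\ref{T:comp}. From now on $Z=B$, and we fix
$\beta\in(\sigma,\alpha)$. Let $L$ and $L'$ be $D$-regular decorations. Every statement
remains true when they are exchanged.

When $k$ is understood, all chains have times in $[0,4^k)$, and we write $L(R)$ for
$L([0,4^k),R)$. The symbol $O_n$ denotes a nonnegative random variable with
\[
 \E O_n\le C2^{\alpha k-cn}.
\]
It may depend on the box under discussion, but not on the chain. The constants depend
on neither.

\subsection{Estimates in boxes}

\begin{lemma}\label{L:size}
For a block $I$ of level $k$ we have $\|L(I)\|\le C2^{\alpha k}$ and
$\E L(I)\ge c2^{\alpha k}$. The lower bound remains true if we allow only chains whose
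points in different unit blocks differ by at least $1$ in every coordinate. For
$0\le h\le k$, the supremum of $L(R)$ over all slabs $R$ of width $2^{k-h}$ is $O_h$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:select}, every chain satisfies $w(A)\le D(5T_0(A)+\cE)$. By
Theorem~\ref{T:exp} and Lemma~\ref{L:tail}, the maximum of $T_0(A)$ has norm at most
$C2^{\alpha k}$.

For a large constant $j$, a unit block has $L\ge1/(2D)$ and oscillation at most $2^j/4$
with probability at least $c$. Apply Lemma~\ref{L:plant} to this event in every rung of
a largest $1$-ladder of level $j$. This produces chains with the required separation and
expected weight at least $c\,\E M_{k-j}(1)\ge c2^{\alpha k}$. For bounded $k$ use a
single unit block.

A chain in a slab of width $2^{k-h}$ meets a number of blocks of level $k-h$ that is
bounded by one copy of $U_h$, the same for all slabs. Its weight is at most this number
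times the largest value of $L$ on such a block. By the Cauchy--Schwarz inequality the
product has mean at most $C2^{\sigma h}(h+1)2^{\alpha(k-h)}$.
\end{proof}

Declare a block $I$ of level $j$ bad if $\osc_IB>K2^j$ or $L(I)+L'(I)>K2^{\alpha j}$. Fix
$K$ so large that Proposition~\ref{P:link} applies.

\begin{lemma}\label{L:box}
There are $l_0$ and $j_1$ such that the following holds for $l_0\le l\le k$ and every box
$R$. Every chain $A$ in $R$, of either decoration, satisfies
\begin{align}
 w(A)&\le C2^{\alpha l}T_l(A)+O_{k-l},\label{e:b1}\\
 2^{\alpha l}T_l(A)&\le CL(R)+O_{k-l},\label{e:b2}\\
 w(A)&\le C2^{\alpha l}\max_{l\le j\le l+j_1}G_j(A)+\tfrac14L(R)+O_{k-l}.\label{e:b3}
\end{align}
\end{lemma}

\begin{proof}
Inequality \eqref{e:b1} follows from Lemmas~\ref{L:select} and~\ref{L:size}. The cube of a
link of $A$ lies between two points of $A$, hence in $R$. So $G_j(A)\le m_j$, where $m_j$
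is the largest size of a $K'$-ladder of level $j$ in $[0,4^k)$ with cubes in $R$.

Condition on $\cS_j$ and take such a ladder. Let $j\ge l_0$, with $l_0$ large. By
Lemmas~\ref{L:size}, \ref{L:stack} and~\ref{L:plant}, each rung independently has
probability at least $c_0$ of carrying a chain of $L$ of weight at least $c2^{\alpha j}$
inside its cube. A binomial variable $X$ with parameters $m_j$ and $c_0$ satisfies
$\E(c_0m_j/2-X)^+\le1$, by the bound $(u-t)^+\le u^2/(4t)$. Hence
\[
 G_j(A)\le m_j\le C2^{-\alpha j}L(R)+\cE_j,\qquad \cE_j\ge0,\quad\E\cE_j\le C.
\]
Use this for $j\ge l+m$ in Proposition~\ref{P:link}, where $m\ge0$. We obtain
\[
 2^{\alpha l}T_l(A)\le C2^{\alpha l}\sum_{l\le j<l+m}2^{\beta(j-l)}G_j(A)
 +C2^{-(\alpha-\beta)m}L(R)+O_{k-l}.
\]
The case $m=0$ is \eqref{e:b2}. For a large constant $m$, combining with \eqref{e:b1} gives
\eqref{e:b3}.
\end{proof}

\begin{lemma}\label{L:net}
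Let $0\le a\le C$ and $n\le k$. If $aL'(R)-L(R)\le O_n$ for each box $R$, then
$\sup_R(aL'(R)-L(R))\le O_n$, with different constants.
\end{lemma}

\begin{proof}
Let the hypothesis hold with mean at most $C2^{\alpha k-c_0n}$, where $c_0\le1$, and put
$h=\lfloor c_0n/(8d)\rfloor$. The probability that some point lies outside
$\Omega=[-2^{k+h},2^{k+h}]^d$ is at most $C4^{-h}$, so this event contributes $O_h$. There
are at most $C2^{c_0n/2}$ boxes in $\Omega$ with corners in $2^{k-h}\Z^d$, and we add up the
errors for all of them. For any $R$, let $R^\circ$ be the largest of these boxes inside $R$,
possibly empty. The set $(R\cap\Omega)\setminus R^\circ$ is covered by $2d$ slabs of width
$2^{k-h}$. So $L'(R\cap\Omega)\le L'(R^\circ)+O_h$ for all $R$ simultaneously, by
Lemma~\ref{L:size}. Finally $L(R)\ge L(R^\circ)$.
\end{proof}

\subsection{A pattern that optimal chains cannot avoid}

Let $J$ be a union of eleven consecutive blocks of level $i\ge2$, called legs. To describe the
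pattern, measure space in units of $2^i$, and translate so that $B(\inf J)=-10\cdot\one$, where
$\one=(1,\dots,1)$. Consider the path that moves linearly during each leg through the points
\begin{gather*}
 -10\cdot\one,\quad -10\cdot\one,\quad -10\cdot\one-10e_1,\quad 5e_2-20e_1,\quad 5e_2,\quad 0,\\
 0,\quad -5e_2,\quad 20e_1-5e_2,\quad 10\cdot\one+10e_1,\quad 10\cdot\one,\quad 10\cdot\one .
\end{gather*}
It is at rest during legs $1$, $6$ and $11$, which we call the three {\bf stages}. The union $J_*$
of legs $5$, $6$ and $7$ is the {\bf core}. Let $Q_*=[-1,1]^d$ in these coordinates.

\begin{defn}
The {\bf pattern} $\cP$ is the following event of the configuration in $J$.
\begin{enumerate}\itemsep0pt
\item During each leg, the displacement of $B$ from its position at the start of the leg stays
within $1/20$ unit of that of the piecewise linear path.
\item On each of the eight legs that are not stages, $L$ and $L'$ are at most $D_02^{\alpha i}$.
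\item On each stage, $L$ and $L'$ are at least $D_12^{\alpha i}$.
\end{enumerate}
\end{defn}

Condition 1 has a positive probability that does not depend on $i$. Fix $D_0$ so large that, on each
leg that is not a stage, 1 and 2 together have probability bounded below. Apply Lemma~\ref{L:stack}
in two quarters of a stage, one for each decoration. It gives values at least
$c2^{(1-\alpha)q}2^{\alpha i}$, and $\alpha<1$. The legs are independent. So for every $D_1$ there are
$i_0$ and $p_*>0$ such that $\P(\cP)\ge p_*$ for all $i\ge i_0$. On $\cP$, every decorated point is at
distance less than one unit from the position of the piecewise linear path at the same time.

\begin{lemma}\label{L:isolate}
Suppose that $\cP$ occurs and that a chain has points in all three stages. Then its points in $J_*$
lie in $Q_*$, its earlier points lie below $Q_*$, and its later points lie above $Q_*$.
\end{lemma}

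\begin{proof}
Let $z$ and $z'$ be the positions of points of the chain in the first and second stages. Points up to
the end of leg $2$ either precede $z$ or belong to legs $1$ and $2$, so all their coordinates are below
$-9$. A point in leg $3$ has first coordinate below $-19$, and cannot follow $z$. A point in leg $4$ has
second coordinate above $4$, and cannot precede $z'$. A point in leg $5$ that precedes $z'$ has second
coordinate below $1$, so it lies in $Q_*$. All points in leg $6$ lie in $Q_*$. The second half of the
pattern is symmetric to the first.
\end{proof}

Put $j=i+8$. In each block $I$ of level $j$, let $J(I)$ be the eleven blocks of level $i$ starting at
$\inf I+4^{j-1}$. On $\cP$ the oscillation of $B$ is at most $42\cdot2^i\le2^j/4$, so
Lemma~\ref{L:plant} applies. Given an event $\cP'\subset\cP$ of the configuration in $J$, let $\Pi(A)$ be
the number of blocks $I$ of level $j$ such that $\cP'$ occurs in $J(I)$ and $A$ meets all three of its
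stages.

\begin{prop}\label{P:pattern}
There are $D_1\ge2^8$, $i_0$ and $\eps>0$ such that the following holds for $i\ge i_0$, $k\ge j$, every box
$R$, and every event $\cP'\subset\cP$ as above with $\P(\cP')\ge\P(\cP)/2$. Any chain $A$ that attains
$L(R)$ satisfies
\[
 2^{\alpha j}\Pi(A)\ge\eps L(R)-O_{k-j}.
\]
\end{prop}

\begin{proof}
Write $L=L(R)$. Let $L^-$ be the maximum of the penalized weight $w(A)-2^{\alpha j}\Pi(A)$ over chains in
$R$, and let $A^-$ attain it. Put $\Delta=L-L^-$. If $A$ attains $L$, then
\begin{equation}\label{e:sandwich}
 2^{\alpha j}\Pi(A^-)\le\Delta\le2^{\alpha j}\Pi(A).
\end{equation}
So it suffices to bound $\Delta$ from below.

Choose $G=\max_{j\le j'\le j+j_1}G_{j'}(A^-)$ disjoint links of $A^-$ of one level. To each assign a block
$I$ of level $j$ in its anchor and a cube $Q$ of side $2^j$ in its cube. Then $(I,Q)$ is a $K''$-rung for a
constant $K''$. Since links meet no bad blocks, the part of $A^-$ between the two ends of the link has weight
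at most $C_12^{\alpha j}$.

Fix $I$, and resample the configuration in $I$ from its conditional law given $\cS_j$. This preserves the
joint law of the whole configuration. Suppose that before resampling $I$ was assigned, with cube $Q$. By
Lemma~\ref{L:plant}, with probability at least $c\P(\cP')$ the new configuration has $\cP'$ in $J(I)$, with all
points of $J(I)$ inside $Q$. Given this, the two parts of $I\setminus J(I)$ are bridges with durations in
$[4^{j-1},4^j]$ and displacements at most $C2^j$. Split each at an integer time near its middle. The
configuration in each of the four halves has a bounded density with respect to its unconditioned law. By
Lemma~\ref{L:size} and Markov's inequality, with conditional probability at least $1/2$ we also have
$L(I\setminus J(I))\le C_22^{\alpha j}$. Neither $C_1$ nor $C_2$ depends on $D_1$.

We claim that on these events the new maximizer meets all three stages in $J(I)$. Let $g_1,g_2,g_3$ be the
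values of $L$ on the stages, and let $L^-$ refer to the old configuration. Delete from $A^-$ the points strictly
between the ends of the link, and insert optimal chains of the three stages. The result is a chain in $R$ with
penalized weight at least
\[
 L^-+g_1+g_2+g_3-(C_1+1)2^{\alpha j}.
\]
On the other hand, the part of any chain outside $I$ is a chain of the old configuration. So a chain that misses
stage $u$ has penalized weight at most
\[
 L^-+g_1+g_2+g_3-g_u+(C_2+8D_0)2^{\alpha j}.
\]
As $g_u\ge D_12^{\alpha i}$, the claim holds once $D_1>2^8(C_1+C_2+8D_0+1)$. Fix such a $D_1$. Summing over $I$
gives
\[
 \E[\Pi(A^-)\mid\cS_j]\ge c\,\E[G\mid\cS_j].
\]
By \eqref{e:b3} with $l=j$, and since $w(A^-)\ge L-\Delta$, we have $C2^{\alpha j}G\ge\frac34L-\Delta-O_{k-j}$.
Together with \eqref{e:sandwich} this gives, for some $\eps>0$,
\begin{equation}\label{e:cond}
 \E[\Delta\mid\cS_j]\ge\eps\,\E[L\mid\cS_j]-O_{k-j}.
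\end{equation}

It remains to remove the conditioning. Let $X$ be $L$ or $L^-$. Resampling $I$ lowers $X$ by at most the weight of
the maximizer in $I$. The Efron--Stein inequality \cite[Theorem~3.1]{BLM} bounds the variance by the expected sum
of the squares of these decreases. Hence
\[
 \E\Var(X\mid\cS_j)\le\E\Big[L\max_IL(I)\Big]\le C(k-j+1)2^{\alpha k}2^{\alpha j}.
\]
Thus $|X-\E[X\mid\cS_j]|\le O_{k-j}$, and \eqref{e:cond} gives $\Delta\ge\eps L-O_{k-j}$.
\end{proof}

\subsection{Improving the constants}

\begin{proof}[Proof of Theorem~\ref{T:comp}]
Put $\gamma=\alpha/2$. The bounds on the mean follow from Lemma~\ref{L:size} and monotonicity. Let $n$ be large and
let $\delta=2^{-c_1n}$, where $c_1\in(0,1)$ is a small constant chosen below. Let $h\le n/4$ be the largest integer
with $4^h\le\delta^{-1/2}$. Call a pair $(a,a')$ of positive numbers {\bf valid at level $i$} if, for blocks $I$ of
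level $i$, both
\[
 e_I=\sup_R\big(aL'(I,R)-L(I,R)\big)^+\quad\text{and}\quad
 e'_I=\sup_R\big(a'L(I,R)-L'(I,R)\big)^+
\]
have mean at most $\delta2^{\alpha i}$. Validity is preserved if $a$ or $a'$ is decreased, and by Lemma~\ref{L:size}
it implies $a,a'\le C$. Inequalities \eqref{e:b1} and \eqref{e:b2} with $l=l_0$ and $k=n$ give
$L'(R)\le CL(R)+O_n$, and similarly with $L$ and $L'$ exchanged. So by Lemma~\ref{L:net}, for small $c_1$ there is a
constant $a_0\in(0,1]$ such that $(a_0,a_0)$ is valid at level $n$.

\medskip\noindent{\em Step 1: errors along a chain.}
Let $(a,a')$ be valid at level $i$. The variables $e_I$ are i.i.d., and $e_I\le CL'(I)$. Put
$\xi=e_I/(C2^{\alpha i})$, with $C\ge1$ so large that $\E\xi e^{2\xi}\le1/4$. Then
\[
 \E e^\xi\le1+\E\xi e^\xi\le1+(\E\xi)^{1/2}(\E\xi e^{2\xi})^{1/2}\le1+\delta^{1/2}/2 .
\]
Hence the sum of the $4^h$ variables $e_I$ in a block of level $i+h$ has norm at most $C2^{\alpha i}$. By
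Lemma~\ref{L:select}, for $k\ge i+h$ and all finite $A\subset[0,4^k)$,
\begin{equation}\label{e:errors}
 \sum_{I\cap A\ne\emptyset}e_I\le C2^{\alpha i}\big(T_{i+h}(A)+\cE\big),\qquad\|\cE\|\le1 .
\end{equation}
The same holds for $e'_I$.

\medskip\noindent{\em Step 2: one improvement.}
Suppose also that $i\ge n$ and $a_0^2/2\le aa'\le1$. Then $a,a'\in[c,C]$. Put $\mu=\sqrt{a/a'}$, so that $\mu\ge a$ and
$1/\mu\ge a'$. One of the events
\[
 \cP\cap\{L(J_*,Q_*)\ge\mu L'(J_*,Q_*)\},\qquad
 \cP\cap\{L'(J_*,Q_*)\ge\mu^{-1}L(J_*,Q_*)\}
\]
has probability at least $\P(\cP)/2$. By symmetry assume that it is the first, and call it $\cP'$. Let $k=i+n$ and
$j=i+8$. Fix a box $R$, and let $A$ attain $L'(R)$.

We turn $A$ into a chain of $L$. In each core counted by $\Pi(A)$, replace the points of $A$ by a chain attaining
$L(J_*,Q_*)$. By Lemma~\ref{L:isolate}, the old points lie in $Q_*$, and the new ones fit between the earlier and later
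points of $A$. Since $L'(J_*,Q_*)\ge D_12^{\alpha i}\ge2^{\alpha j}$, the new weight is at least
\[
 \mu L'(J_*,Q_*)\ge a\,w(A\cap J_*)+(\mu-a)2^{\alpha j}.
\]
In each block $I$ of level $i$ outside these cores that meets $A$, let $R_I$ be the box spanned by the first and last
points of $A\cap I$. Replace $A\cap I$ by a chain attaining $L(I,R_I)\ge a\,w(A\cap I)-e_I$. The result is a chain in $R$,
and therefore
\begin{equation}\label{e:transfer}
 L(R)\ge aL'(R)+(\mu-a)2^{\alpha j}\Pi(A)-\sum_{I\cap A\ne\emptyset}e_I .
\end{equation}
By \eqref{e:errors} and \eqref{e:b2} with $l=i+h$, the last sum is at most $\eta L'(R)+O_n$, where
$\eta=C2^{-\alpha h}$. Applying Proposition~\ref{P:pattern} to $L'$, we obtain
\[
 L(R)\ge\big(a+\eps(\mu-a)-\eta\big)L'(R)-O_n .
\]
The same replacement in the other direction, without using cores, gives $L'(R)\ge(a'-\eta)L(R)-O_n$. The constants in
$O_n$ do not depend on $c_1$, because $h\le n/4$. So we can fix $c_1$ small enough that, by Lemma~\ref{L:net} and for all
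large $n$, the pair
\[
 \big(a+\eps(\mu-a)-\eta,\ a'-\eta\big)
\]
is valid at level $i+n$. From now on $\eta\le C2^{-cn}$.

\medskip\noindent{\em Step 3: iteration.}
If $y=aa'$, the product of the new pair is at least $y+\eps(\sqrt y-y)-C\eta$. If it exceeds $1$, decrease one of the two
numbers to make it $1$. Since $\sqrt y-y\ge c(1-y)$ on $[a_0^2/2,1]$, the new product $\tilde y$ satisfies
\[
 0\le1-\tilde y\le(1-c)(1-y)+C\eta .
\]
Start from $(a_0,a_0)$ and repeat $n$ times. The product stays above $a_0^2-Cn\eta\ge a_0^2/2$. We arrive at a pair
$(a_n,a_n')$ that is valid at level $i=n^2+n$, with $0\le1-a_na_n'\le C2^{-cn}$.

Let $N\ge4^{n^2+2n}$, and choose $k$ with $4^{k-1}<N\le4^k$. Take a chain attaining $L'([0,N))$. Discard its part in the
last block of level $i$ if that block is incomplete, and make the replacement of Step~2 without using cores. By
\eqref{e:errors} and Theorem~\ref{T:exp},
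\[
 \E\big(a_nL'([0,N))-L([0,N))\big)^+\le C2^{\alpha i}2^{\alpha(k-i-h)}\le C2^{-cn}N^\gamma .
\]
The same bound holds for $(a_n'L-L')^+$. Since $L-a_nL'=(1-a_na_n')L+a_n(a_n'L-L')$, we conclude that
\[
 \E\big|L([0,N))-a_nL'([0,N))\big|\le C2^{-cn}N^\gamma\qquad(N\ge4^{n^2+2n}).
\]
Comparing $n$ and $n+1$ for a large $N$ gives $|a_n-a_{n+1}|\le C2^{-cn}$. So $a_n$ converges to some $\kappa\in[c,C]$, and
$|a_n-\kappa|\le C2^{-cn}$. For large $N$, take $n=\lfloor\sqrt{\log_4N}\rfloor-1$. Bounded values of $N$ are covered by
increasing $C$.
\end{proof}

\section{The limit theorems}\label{s:walks}

\begin{proof}[Proof of Theorem~\ref{T:BM}]
Let $L'$ be the decoration with one point $(u,B(u))$ of weight $1$ for each $u\in\N$. Put $r(N)=\E L'([0,N))$, which is of
order $N^\gamma$. For an integer $q\ge1$, let $L_q$ consist of the points $(u/q,B(u/q))$, $u\in\N$, with weight $1/r(q)$. By
Lemma~\ref{L:tail}, these decorations are $D$-regular with $D$ independent of $q$. Let
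\[
 \Lambda_N=N^{-\gamma}\LIS\big((B(u/N))_{0\le u<N}\big).
\]
Theorem~\ref{T:comp} and Brownian scaling give numbers $\lambda_q$, namely $q^{-\gamma}r(q)$ times the constants $\kappa$ of
that theorem, such that
\[
 \E|\Lambda_{qN}-\lambda_q\Lambda_N|\le C\epsilon(N)\qquad\text{for all }q,N\ge1 .
\]
Take expectations along $N=q^i$. As $\E\Lambda_N$ is bounded above and below, we must have $\lambda_q=1$. Comparing both
$\Lambda_N$ and $\Lambda_{N'}$ with $\Lambda_{NN'}$ shows that the sequence is Cauchy in $L^1$. Its limit $\Lambda$ satisfies
$\E|\Lambda_N-\Lambda|\le C\epsilon(N)$ and $\E\Lambda>0$. By Lemma~\ref{L:tail} and Fatou's lemma, $\|\Lambda\|\le C$.

Cut $[0,1]$ into $m$ equal intervals, and let $\Lambda^{(1)},\dots,\Lambda^{(m)}$ be the independent copies of $\Lambda$
obtained by rescaling them. Passing to the limit in $\Lambda_{mN}$ gives $\Lambda\ge m^{-\gamma}\sum_{u\in F}\Lambda^{(u)}$
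whenever the ranges of $B$ on the intervals indexed by $F$ are increasing. Singletons $F$ show that
$\P(\Lambda=0)\le\P(\Lambda=0)^m$, so $\Lambda>0$ almost surely. For even $m$, with positive probability the odd intervals have
increasing ranges and all have $\Lambda^{(u)}\ge\E\Lambda/2$. Then $\Lambda\ge m^{1-\gamma}\,\E\Lambda/4$, so the support is
unbounded.
\end{proof}

For part (ii) of Theorem~\ref{T:RW} we need a rate in the invariance principle.

\begin{theorem}[G\"otze and Zaitsev \cite{GZ1,GZ2}]\label{t:GZ}
Let $S$ be as in Theorem~\ref{T:RW}(ii). There is $C$ such that, for every $m$, one can couple $S$ with $B$ so that
$\E\max_{i\le m}|S(i)-B(i)|^p\le Cm$.
\end{theorem}

Let $S$ be as in Theorem~\ref{T:RW}, with $S(0)=0$, and put $a(m)=\E\LIS_m$. This sequence is non-decreasing and subadditive.
By Donsker's theorem there are $\zeta_m\to0$ and couplings such that
\begin{equation}\label{e:couple}
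 \max_{i\le m}\big|S(i)/\sqrt m-B(i/m)\big|\le\zeta_m
\end{equation}
with probability at least $1-\zeta_m$. Under the assumption of (ii), Theorem~\ref{t:GZ} lets us take $\zeta_m\le Cm^{-c}$.

For a given $m$, use independent copies of this coupling in consecutive unit blocks. Call a block well coupled if its copy of
\eqref{e:couple} holds. Let $L^{(m)}$ be the decoration that places the points
\[
 \Big(u+\frac im,\ B(u)+\frac{S(um+i)-S(um)}{\sqrt m}\Big),\qquad0\le i<m,
\]
with weight $1/a(m)$ in each well coupled block $[u,u+1)$, and no points in the other blocks. By Lemma~\ref{L:tail}, once
$\zeta_m$ is small it is $D$-regular with $D$ independent of $m$. If the first $M$ blocks are well coupled, then on $[0,M)$ its
positions differ from those of $S/\sqrt m$ by a shift that is constant on each block and has size at most $M\zeta_m$. The next
lemma shows that such shifts are harmless.

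\begin{lemma}\label{L:walkslab}
Let $\Gamma_m(h)$ be the largest length of an increasing subsequence of $S|_{[0,m)}$ with values in some slab of width
$2^{-h}\sqrt m$. Put $q=4^h$ and $m'=\lceil m/q\rceil$. There is $c_0>0$ such that, if $q\le m$ and $q^3\zeta_{m'}\le c_0$, then
\[
 a(m)\ge c2^{\alpha h}a(m')\qquad\text{and}\qquad\E\Gamma_m(h)\le C2^{-ch}a(m).
\]
\end{lemma}

\begin{proof}
Use the coupling with $m'$ steps per block, on $q$ blocks. By Lemma~\ref{L:tail}, the event that some block is not well coupled
contributes at most $Cq\,a(m')(q\zeta_{m'})^{1/2}\le Ca(m')$ to any of the expected lengths below. Off this event, the separated
chains of Lemma~\ref{L:size} are increasing subsequences of $S$. Therefore $a(qm')\ge(c2^{\alpha h}-C)a(m')$. Together with
$a(m')\le a(qm')\le2a(m)$, this proves the first claim.

Off the same event, $S/\sqrt{m'}$ stays within $1/2$ of $B$. So a subsequence counted by $\Gamma_m(h)$ gives a loose chain that
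meets at most $U_h$ unit blocks. Bounding the contribution of each block by the largest one gives
$\E\Gamma_m(h)\le C2^{\sigma h}(h+1)a(m')$. Now use the first claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:RW}]
Suppose that $h$ is as in Lemma~\ref{L:walkslab}, that $2M\zeta_m<2^{-h}$, and that the first $M$ blocks are well coupled. Take
either an increasing subsequence of $S|_{[0,Mm)}/\sqrt m$ or a chain of $L^{(m)}$. In each block, delete the points that are within
$2^{-h}$ of its first point in that block in at least one coordinate. What remains is increasing in both models. The points deleted
from one block lie in $d$ slabs of width $2^{-h}$. Hence
\[
 \E\Big|\frac{\LIS_{Mm}}{a(m)}-L^{(m)}([0,M))\Big|\le CM\big(2^{-ch}+(M\zeta_m)^{1/2}\big).
\]
With a suitable $h$, the right side is at most $1$ in each of two cases:
\begin{enumerate}\itemsep0pt
\item[(a)] $M$ is fixed and $m$ is large enough;
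\item[(b)] the assumption of (ii) holds, $m$ is large, and $M\le m^{\nu}$ for a small constant $\nu>0$.
\end{enumerate}
In case (b), take $2^h$ to be a small power of $m$, and then choose $\nu$.

Let $B_M(t)=B(Mt)/\sqrt M$. Apply Theorem~\ref{T:comp} to $L^{(m)}$ and the decoration $L'$ used in the proof of
Theorem~\ref{T:BM}, and then apply Theorem~\ref{T:BM}. This gives numbers $\kappa_m\in[c,C]$, not depending on $M$, such that in both
cases
\begin{equation}\label{e:final}
 \E\left|\frac{\LIS_{Mm}}{\kappa_m\,a(m)M^\gamma}-\Lambda(B_M)\right|\le C\epsilon(M).
\end{equation}

To prove (i), fix a large $M$ and let $m=\lfloor n/M\rfloor$. We have $0\le\LIS_n-\LIS_{Mm}\le M$, and $a(m)\to\infty$ by
Lemma~\ref{L:walkslab}. So \eqref{e:final} gives
\[
 \limsup_{n\to\infty}\E\left|\frac{\LIS_n}{a(n)}-\frac{\Lambda(B_M)}{\E\Lambda}\right|\le C\epsilon(M).
\]
In the same coupling, the uniform distance between $S(\lfloor n\,\cdot\rfloor)/\sqrt n$ and $B_M$ on $[0,1]$ tends to $0$ in
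probability. Letting $M\to\infty$ proves the joint convergence. Moments converge because $\|\LIS_n\|\le Ca(n)$. Using \eqref{e:final}
with both $M$ and $qM$ shows that $a(qn)/a(n)\to q^\gamma$ for every integer $q\ge1$. As $a$ is monotone, it is regularly varying with
index $\gamma$.

To prove (ii), put $f(n)=a(n)/n^\gamma$. Taking expectations in \eqref{e:final} gives
\[
 f(Mm)=g(m)\big(1+O(\epsilon(M))\big)\qquad(M\le m^\nu),
\]
where $g(m)>0$ does not depend on $M$. For large $n$ take $m=\lfloor n^{1-\nu'}\rfloor$, with $\nu'>0$ so small that
$2n/m+1\le m^\nu$. Every $n'\in[n,2n]$ lies between $Mm$ and $(M+1)m$ for some $M$ with $n^{\nu'}/2\le M\le m^\nu-1$. Since $a$ is
monotone, it follows that
\[
 f(n')/f(n)=1+O(\epsilon(n))\qquad(n\le n'\le2n).
\]
The errors are summable along $n,2n,4n,\dots$, and their sum is $O(\epsilon(n))$ after decreasing the constant in $\epsilon$. So $f$
converges to a limit $c_S\in(0,\infty)$ at the stated rate.
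\end{proof}

\section{Open Questions}\label{s:open}

Our description of the exponent and of the limit is indirect, and the most obvious remaining problem is to make it explicit.

\begin{question}
What is the value of $\gamma_2$? Does the law of $\Lambda$ have a density?
\end{question}

The rate $e^{-c\sqrt{\log n}}$ comes from spending $n$ levels on each of $n$ improvements in Section~\ref{s:comp}.

\begin{question}
Does Theorem~\ref{T:BM} hold with an error that is a negative power of $n$?
\end{question}

We have proved convergence of the optimal length, but not of the optimal subsequence.

\begin{question}
Do the rescaled time sets of longest increasing subsequences converge to a random compact subset of $[0,1]$ that is determined by $B$?
\end{question}

Finally, Lemmas~\ref{L:slab} and~\ref{L:gap} use the independence of the coordinates of $B$. It makes the same Cauchy process appear at
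the zeros and at the record times of $B^1$.

\begin{question}
Does Theorem~\ref{T:RW} hold for every non-singular covariance matrix, with an exponent and a limit that depend on the matrix?
\end{question}

\end{document}
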